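\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}

\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{que}[thm]{Question}

\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\etop}{e_{\mathrm{top}}}
\DeclareMathOperator{\bw}{bw}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\glct}{glct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}

\begin{document}

\title[Bottom weights of klt del Pezzo surfaces]{Bottom weights and log canonical thresholds of klt del Pezzo surfaces}
\author{Claude}
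\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complex klt del Pezzo surface $X$ has a nonzero section of $-mK_X$ for some $1\le m\le14$, and that its global log canonical threshold is at most $21/2$. Both bounds are attained by a surface of degree $154$ in $\bP(77,45,19,14)$, so this confirms a conjecture of Totaro. As a corollary, every surface of Fano type has an $m$-complement with $m\le14$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a klt del Pezzo surface over $\bC$. Its \emph{bottom weight} $\bw(X)$ is the least positive integer $m$ with $|-mK_X|\neq\emptyset$, and its \emph{global log canonical threshold}, or $\alpha$-invariant, is
\[
\glct(X)=\inf\{\lct(X,B)\mid 0\le B\sim_\bQ-K_X\}.
\]
Clearly $\glct(X)\le\bw(X)$. When $X$ is smooth or has Du Val singularities, Riemann--Roch gives $\bw(X)=1$. For general quotient singularities the correction terms in Riemann--Roch can make many anti-plurigenera vanish. Nevertheless, although klt del Pezzo surfaces form an unbounded family, their bottom weights are bounded. This is part of the boundedness of complements, due to Shokurov \cite{Sho00} for surfaces and to Birkar \cite{Bir19} in all dimensions. One would like to know the optimal bound.

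The known examples with large bottom weight lie in weighted projective spaces. Johnson and Koll\'ar \cite{JK01} found hypersurfaces of bottom weight $13$, and Kim and Park \cite{KP15} a complete intersection of bottom weight $14$. Totaro \cite[Section 8]{Tot24} found a surface
\[
X_{154}\subset\bP(77,45,19,14)
\]
with bottom weight $14$ and global log canonical threshold $21/2$, and conjectured that it maximizes both invariants. The first explicit upper bounds were given by Liu \cite{Liu23}. They are about $10^{10^{10.5}}$ for the bottom weight and $10^{10^{10.2}}$ for the threshold. More recently, complements on log surfaces were studied in \cite{Com26} through the cyclic cover attached to a complement of minimal index. This cover has geometric genus one, and the action on its transcendental lattice restricts the index, the extremal value there being $66$. In this paper we prove Totaro's conjecture.

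\begin{thm*}
Let $X$ be a klt del Pezzo surface. Then
\begin{enumerate}
\item $|-mK_X|\neq\emptyset$ for some $1\le m\le14$;
\item $\glct(X)\le21/2$, and $\glct(X)\le10$ unless $\bw(X)=14$.
\end{enumerate}
\end{thm*}

The proof describes the surfaces of large bottom weight more precisely. Let $n=\bw(X)\ge13$. As in \cite{Com26}, we take the cyclic cover of degree $n$ defined by a member $D$ of $|-nK_X|$. Two-forms on the cover with small poles give sections of lower multiples of $-K_X$, so the minimality of $n$ forces many adjoint linear systems to be trivial. For a suitable $D$, we deduce that the curves of the minimal model $S$ which lie over $D$ and over the singular points of $X$ are smooth and rational. If $t$ is their number, a comparison of Euler numbers gives
\[
n+t+K_S^2\le23
\]
(Proposition \ref{prop:count}). On the other hand $t$ cannot be small, since these curves support a divisor of positive self-intersection. It follows that $S$ is a K3 surface (Proposition \ref{prop:K3}), and then that $n\le14$ and $\lct(X,D)\le3/4$ (Theorem \ref{thm:large}). The last step uses fixed points of non-symplectic automorphisms \cite{AST11}. K3 covers are also the tool by which the largest index of a klt Calabi--Yau surface is determined in \cite[Proposition 6.1]{ETW22}. We use no classification of del Pezzo surfaces and make no assumption on the Picard number.

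The theorem is proved in section 2, together with its consequence for complements. Section 3 discusses sharpness and the role of the hypotheses, and lists some questions.

\smallskip

\paragraph*{\bf Conventions}
The ground field is $\bC$, and we follow \cite{KM98} for singularities of pairs. A klt del Pezzo surface is a projective klt surface with $-K_X$ ample. Such a surface is rational and has quotient singularities. An $m$-complement of $X$ is a divisor $\frac1mD$ with $D\in|-mK_X|$ such that $(X,\frac1mD)$ is lc. A reduced curve on a smooth surface is \emph{nodal} at a point if it is smooth or has an ordinary double point there. It is a \emph{rational forest} if it is everywhere nodal, its components are smooth rational curves, and its dual graph has no cycles. The valency $\val(C)$ of a component is taken in the dual graph, and a \emph{fork} is a component of valency at least $3$.

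\section{Proof of main theorem}

We first recall two criteria in terms of adjoint linear systems.

\begin{lem}[{\cite[Lemma 2.1 and Corollary 2.3]{Zhu16}}]\label{lem:adjoint}
\leavevmode
\begin{enumerate}
\item A reduced curve $\Sigma$ on a smooth projective surface $Y$ with $H^0(\Sigma,\omega_\Sigma)=0$ is a rational forest. If $Y$ is rational, this vanishing is equivalent to $|K_Y+\Sigma|=\emptyset$.
\item An integral curve $C$ on a projective rational surface $X$ with rational singularities is smooth and rational if and only if $|K_X+C|=\emptyset$.
\end{enumerate}
\end{lem}

We also need Shokurov's theorem on non-exceptional surfaces.

\begin{thm}[{\cite[Theorem 2.3]{Sho00}, see also \cite[Lemma 3.1]{Liu23}}]\label{thm:shokurov}
Let $X$ be a klt del Pezzo surface. If $(X,B)$ is not klt for some effective $B\sim_\bQ-K_X$, then $X$ has an $m$-complement with $m\in\{1,2,3,4,6\}$.
\end{thm}

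From here through Theorem \ref{thm:large}, $X$ is a klt del Pezzo surface with $n=\bw(X)\ge7$. We fix $D\in|-nK_X|$ with the largest possible number of components, counted with multiplicity. By Theorem \ref{thm:shokurov} the pair $(X,\frac1nD)$ is klt. Let $\pi:Y\to X$ be the minimal resolution, and let $\Sigma\subset Y$ be the reduced curve formed by the strict transform of $D$ and all the exceptional curves. Since $\pi_*(K_Y+\Sigma)\le K_X+D\sim-(n-1)K_X$, Lemma \ref{lem:adjoint} shows that $\Sigma$ is a rational forest.

Our choice of $D$ has the following consequence.

\begin{lem}\label{lem:rigid}
Every component $C$ of $D$ satisfies $h^0(X,\cO_X(C))=1$.
\end{lem}

\begin{proof}
Suppose $|C|$ contains a pencil. By the choice of $D$ all its members are integral. As $|K_X+C|=\emptyset$, they are smooth rational curves. Let $X'\to\bP^1$ be the normalized graph of the pencil. Each fiber is finite over $X$ and pushes forward to a member of the pencil. It is therefore irreducible and generically reduced, hence reduced, being a Cartier divisor on a normal surface. It maps birationally onto a smooth rational curve, so it is isomorphic to $\bP^1$. Thus $X'$ is a Hirzebruch surface. Then $|-K_{X'}|\neq\emptyset$, and so $|-K_X|\neq\emptyset$, a contradiction.
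\end{proof}

This is already enough to show that $D$ is rather singular.

\begin{prop}\label{prop:notlc}
The pair $(X,D)$ is not lc.
\end{prop}

\begin{proof}
Suppose it is lc. In particular $D$ is reduced. Write $\pi^*K_X=K_Y+\Delta$, so that $E=\lceil\Delta\rceil$ is the reduced exceptional divisor over the non Du Val points. Let $F$ be the sum of the strict transform of $D$ and the exceptional curves over the Du Val points lying on $D$. Put $M=2K_Y+E+F$. For a component $\Gamma$ of $F$, adjunction gives
\[
(M.\Gamma)=(K_Y.\Gamma)-2+\val(\Gamma),
\]
where the valency is taken in $\Sigma$. We claim that this is nonnegative.

Let $\Gamma$ be the strict transform of a component $C$ of $D$. By Lemma \ref{lem:rigid} and Riemann--Roch we have $(\Gamma^2)\le-1$, that is, $(K_Y.\Gamma)\ge-1$. Since $K_X+D$ is ample and $(X,D)$ is lc,
\[
0<(K_X+D.C)\le(K_Y+\Sigma.\Gamma)=\val(\Gamma)-2.
\]
Hence $(M.\Gamma)\ge0$. Next let $\Gamma$ lie over a Du Val point on $D$. Then $D\sim-nK_X$ is Cartier at that point, and log canonicity forces $\pi^*D$ to be reduced over it. So $0=(\pi^*D.\Gamma)=\val(\Gamma)-2$ and $(M.\Gamma)=0$. This proves the claim.

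As $F$ is a rational forest, it follows that $H^0(F,M|_F)\neq0$. Now $M-F=K_Y+\lceil\pi^*K_X\rceil$, so $R^1\pi_*\cO_Y(M-F)=0$ by Kawamata--Viehweg vanishing. Moreover $\pi_*\cO_Y(M-F)=\cO_X(2K_X)$, because $E\ge\lfloor2\Delta\rfloor$. Therefore
\[
H^1(Y,M-F)=H^1(X,2K_X)=H^1(X,-K_X)^*=0,
\]
and $|M|\neq\emptyset$. But $\pi_*M=2K_X+D\sim-(n-2)K_X$, contrary to the definition of $n$.
\end{proof}

We now pass to a cyclic cover. There is a rational section of $\omega_X^{\otimes n}$ with divisor $-D$. It is not a proper power of a rational pluricanonical form, by the minimality of $n$. Adjoining its $n$-th root $\omega$ gives a cyclic extension of $\bC(X)$ with Galois group $G$ of order $n$, and $G$ acts on the rational two-form $\omega$ by a faithful character $\chi$.

Let $Z$ be the minimal resolution of the normalization of $Y$ in this extension. Let $\Sigma_Z$ be the reduced preimage of $\Sigma$, and put $U=Z\setminus\Sigma_Z$. Then $G$ acts on $Z$, freely on $U$, and $\omega$ has no zeros or poles on $U$. The cover is locally toric, so $\Sigma_Z$ has simple normal crossings. A component of $\Sigma_Z$ either dominates a component of $\Sigma$, or lies in a chain over a node of $\Sigma$ and meets the rest of $\Sigma_Z$ in exactly two points.

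For a prime divisor $V$ on or over $Z$, let $e(V)$ be the order of its inertia group in $G$. For a two-form $\eta$ put
\[
a_\eta(V)=\frac{1+\ord_V\eta}{e(V)}.
\]
By the Hurwitz formula, $a_\omega(V)$ is the log discrepancy of $(X,\frac1nD)$ at the divisor over $X$ induced by $V$, and by Kummer theory its denominator is $e(V)$. In particular $\omega$ is regular on $Z$. If $\eta$ is a $G$-eigenform and $V$ dominates a curve $C\subset X$, we also write $e(C)$ and $a_\eta(C)$. For a component $C$ of $D$, its coefficient $b(C)\in(0,1)$ in $\frac1nD$ is a multiple of $1/e(C)$.

Let $\eta\neq0$ be an eigenform with character $\chi^j$, where $1\le j\le n$. We say that a component $C$ of $D$ \emph{obstructs} $\eta$ if
\[
a_\eta(C)\le-j\,b(C).
\]

\begin{lem}\label{lem:obstruct}
Let $\eta$ be an eigenform which is regular on $U$ and is not a constant multiple of $\omega$. Then some component of $D$ obstructs $\eta$. If there is only one such component $C$, then $a_\eta(C)<-1/e(C)$.
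\end{lem}

\begin{proof}
The quotient $\xi=\eta/\omega^{\otimes j}$ is $G$-invariant, so it is a rational section of $\cO_X(-(j-1)K_X)$. It has no poles outside $D$, and its order along a component $C$ of $D$ is the integer $a_\eta(C)-1+jb(C)$. Thus $\xi$ has a pole along $C$ exactly when $C$ obstructs $\eta$. If there is no pole, then $j=1$ by the definition of $n$, and $\xi$ is constant. This proves the first assertion.

Suppose $C$ is the only obstructing component and $a_\eta(C)\ge-1/e(C)$. Since $b(C)\ge1/e(C)$, we get $j=1$ and $a_\eta(C)=-b(C)$. Then $\xi$ is a rational function with polar divisor $C$, which contradicts Lemma \ref{lem:rigid}.
\end{proof}

A form with at most logarithmic poles along $\Sigma_Z$ has $a_\eta\ge0$ on all divisors, so nothing obstructs it. Decomposing into eigenspaces, we obtain

\begin{cor}\label{cor:log}
$H^0(Z,K_Z+\Sigma_Z)=H^0(Z,K_Z)=\bC\omega$.
\end{cor}

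Hence $Z$ has a unique minimal model $\varphi:Z\to S$, and $G$ acts on $S$. We write $K_S$ for the effective divisor of $\omega$ on $S$. Since $\omega$ vanishes along the $\varphi$-exceptional curves, these lie in $\Sigma_Z$. So $U\cong S\setminus\Theta$, where $\Theta=\varphi(\Sigma_Z)$. Let $T$ be the one-dimensional part of $\Theta$, and $t$ its number of irreducible components. Then $T$ contains the support of $K_S$ and every curve fixed pointwise by a nontrivial element of $G$. Pulling back the ample divisor $D$ to $Z$ and pushing it forward to $S$, we see that
\begin{equation}\label{eq:big}
T\text{ supports a divisor of positive self-intersection.}
\end{equation}

From here through Theorem \ref{thm:large} we assume that $n\ge13$.

\begin{prop}\label{prop:count}
We have $q(S)=0$, the curve $\Sigma_Z$ is a rational forest, and
\begin{equation}\label{eq:count}
n+t+K_S^2\le23.
\end{equation}
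\end{prop}

\begin{proof}
Let $q=q(S)$. As $p_g(S)=1$ and $S$ is not ruled, $q\le2$. By Corollary \ref{cor:log} and the residue sequence, $H^0(\omega_{\Sigma_Z})$ injects into $H^1(Z,K_Z)$. Therefore
\[
b_1(\Theta)\le b_1(\Sigma_Z)\le2h^0(\omega_{\Sigma_Z})\le2q\le4.
\]
A primitive $n$-th root of unity has degree at least $6$ over $\bQ$, so $\chi$ does not occur in $H^1(S,\bC)$, $H^3(S,\bC)$ or $H^1(\Theta,\bC)$. Let $r$ be its multiplicity in $H^2(S,\bC)$.

Since $G$ acts freely on $U$, the virtual representation
\[
\sum(-1)^iH^i_c(U,\bC)=\sum(-1)^iH^i(S,\bC)-\sum(-1)^iH^i(\Theta,\bC)
\]
is a multiple of the regular one. So its dimension is $n$ times the multiplicity of $\chi$. The spaces $H^0(\Theta,\bC)$ and $H^2(\Theta,\bC)$ are permutation representations, in which $\chi$ occurs once for each free orbit. It follows that
\[
\etop(S)=nr+t'+c'-b_1(\Theta),
\]
where $t'$ and $c'$ count the components of $T$ and the connected components of $\Theta$ with nontrivial stabilizer. We have $c'\ge1$, as the cover is ramified along $D$. Noether's formula reads $\etop(S)=24-12q-K_S^2$, so
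\begin{equation}\label{eq:count2}
nr+t'+K_S^2\le23-10q.
\end{equation}
In particular $r\le1$.

Let $f$ be the number of free orbits of components of $T$, and $f'$ the number of free orbits of $\varphi$-exceptional curves. A component of $\Sigma_Z$ with trivial stabilizer cannot dominate a component of $D$, so it is contracted by $Z\to X$. Such curves have negative definite intersection matrix. Together with $\omega$, they show that $\chi$ occurs at least $1+f+f'$ times in $H^2(Z,\bC)$. This multiplicity equals $r+f'$, so $r=1$ and $f=0$.

Thus $t'=t\ge1$, and \eqref{eq:count2} gives $q=0$ and \eqref{eq:count}. Finally $H^0(\omega_{\Sigma_Z})=0$, so $\Sigma_Z$ is a rational forest by Lemma \ref{lem:adjoint}.
\end{proof}

To get a lower bound for $t$ from \eqref{eq:big}, we must control the singularities of $T$. Let $P\in T$, let $H\subset G$ be its stabilizer, and let $x,y$ be any local analytic coordinates at $P$ in which $H$ acts diagonally. By a \emph{$D$-valuation} at $P$ we mean a valuation $v=\ord_V/e(V)$, where $V\subset Z$ dominates a component $C$ of $D$ and $\varphi(V)=P$. We write $a_\eta(v)$, $e(v)$ and $b(v)$ for $a_\eta(V)$, $e(V)$ and $b(C)$. Note that $b(v)\ge1/|H|$. A germ of a section of $\omega_S(T)$ is called \emph{logarithmic} if it lies in $\varphi_*\omega_Z(\Sigma_Z)$.

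\begin{lem}\label{lem:local}
\leavevmode
\begin{enumerate}
\item Every $D$-valuation $v$ at $P$ is monomial in $x,y$, takes integer values on $H$-invariant meromorphic functions, and satisfies $v(x)+v(y)+v(K_S)<1$.
\item Let $\eta_0$ be a germ at $P$ of an $H$-eigensection of $\omega_S(T)$ which is not logarithmic. Let $1\le j\le n$ be any integer such that $\chi^j|_H$ is its character. Then some $D$-valuation $v$ at $P$ satisfies
\begin{equation}\label{eq:obstruct}
a_{\eta_0}(v)\le-j\,b(v).
\end{equation}
If there is only one such $v$, then $a_{\eta_0}(v)<-1/e(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The inertia group of $V$ lies in $H$ and acts faithfully on the normal bundle of $V$. Hence $v$ is integral on $H$-invariant functions, and $a_\theta(v)\in\bZ$ for the invariant form $\theta=dx\wedge dy/xy$. We have $a_\theta(v)\ge0$ and
\[
a_\theta(v)+v(x)+v(y)+v(K_S)=a_\omega(v)=1-b(v)<1.
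\]
So $a_\theta(v)=0$. This means that $V$ is an lc place of the curve $xy=0$, hence is monomial.

(2) Let $T'$ be the connected component of $T$ through $P$, and $\Sigma'$ its reduced preimage in $Z$. Since $\Sigma'$ is connected and $q(Z)=0$, we have $H^1(Z,K_Z+\Sigma')=H^1(Z,-\Sigma')^*=0$. Thus $H^1(S,\varphi_*\omega_Z(\Sigma'))=0$, and $H^0(S,K_S+T')$ surjects onto the finite length quotient $\omega_S(T')/\varphi_*\omega_Z(\Sigma')$. Lift the class that equals $\eta_0$ at $P$ and is zero elsewhere, and project the lift to the $\chi^j$-eigenspace of $H^0(S,K_S+T)$. After rescaling we get an eigenform $\eta$ such that $\eta-\eta_0$ is logarithmic at $P$, and $\eta$ is logarithmic outside the orbit of $P$.

This form is regular on $U$ and is not a constant multiple of $\omega$. Each component $C$ obstructing it has $a_\eta(C)<0$, so it comes from a $D$-valuation $v$ at $P$ with $a_{\eta_0}(v)=a_\eta(C)$. Now apply Lemma \ref{lem:obstruct}.
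\end{proof}

\begin{prop}\label{prop:nodal}
\leavevmode
\begin{enumerate}
\item The components of $T$ are smooth rational curves of self-intersection at most $-2$.
\item The support of $K_S$ is a rational forest.
\item If $T$ is not a rational forest, then $G$ has a fixed point $P$ such that the elements acting as scalars on the tangent space at $P$ form a subgroup of index two.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose $T$ is not nodal at $P$. Consider an $H$-invariant union of branches of $T$ at $P$ which is not nodal, and is minimal with these properties. Let $f$ be a semi-invariant equation for it. An orbit of branches which is nodal consists either of one smooth branch, or of two transverse smooth branches exchanged by $H$; we call the latter a \emph{pair}. So $f=0$ is one of the following:
\begin{enumerate}
\item[(a)] a single orbit;
\item[(b)] two invariant smooth branches which are tangent;
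\item[(c)] three invariant smooth branches which are pairwise transverse;
\item[(d)] two pairs;
\item[(e)] a pair and an invariant smooth branch.
\end{enumerate}

We first rule out (a)--(d). In these cases we can choose $x,y$ so that the Newton polygon of $f$ has a single compact edge, joining monomials $x^{h\beta}y^\epsilon$ and $y^{h\alpha+\epsilon}$ with $\gcd(\alpha,\beta)=1$. Indeed, in (a) all branches have the same Newton polygon, and we get $\epsilon=0$ and $h\alpha,h\beta\ge2$. In (b) we take one branch to be $y=0$, and get $\epsilon=h=\alpha=1$ and $\beta\ge2$. In (c) the group $H$ acts by scalars, and general linear coordinates give $\epsilon=0$ and $(\alpha,\beta,h)=(1,1,3)$. In (d) no branch is tangent to an axis, so $\epsilon=0$ and $(\alpha,\beta,h)=(1,1,4)$.

For integers $\lambda\ge1$ and $\mu\ge1-\epsilon$ with $\alpha\lambda+\beta\mu=h\alpha\beta-1$, put
\[
\eta_{\lambda,\mu}=\frac{x^\lambda y^{\mu+\epsilon}}{f}\cdot\frac{dx\wedge dy}{xy}.
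\]
This is an eigensection of $\omega_S(T)$. It has a double pole along the monomial divisor of weights $(\alpha,\beta)$, so it is not logarithmic. Let $v$ be a $D$-valuation at $P$. By Lemma \ref{lem:local}(1), the number $\delta=v(y^{h\alpha}/x^{h\beta})$ is an integer. At most one $v$ has $\delta=0$, and it satisfies $a_{\eta_{\lambda,\mu}}(v)=-1/e(v)$. So by Lemma \ref{lem:local}(2), the inequality \eqref{eq:obstruct} holds for $\eta_{\lambda,\mu}$ and some $v$ with $\delta\neq0$.

If $\delta\ge1$, then $v(f)\le v(x^{h\beta}y^\epsilon)$ and $v(x)+v(y)<1$ give
\begin{equation}\label{eq:estimate}
a_{\eta_{\lambda,\mu}}(v)\ge\frac1\alpha\Big(\frac{\mu\delta}{h}-v(x)\Big),
\qquad
v(x)<\frac{h\alpha-1}{h(\alpha+\beta)}.
\end{equation}
If $\delta\le-1$, the same estimates hold with $(x,\alpha,\beta,\mu,\delta)$ replaced by $(y,\beta,\alpha,\lambda,-\delta)$. We therefore have a contradiction as soon as $\lambda,\mu$ can be chosen with
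\begin{equation}\label{eq:choice}
(\alpha+\beta)\lambda\ge h\beta-1,\qquad(\alpha+\beta)\mu\ge h\alpha-1.
\end{equation}
Note that \eqref{eq:choice} implies $\lambda\ge1$ and $\mu\ge1-\epsilon$.

In case (b) take $(\lambda,\mu)=(\beta-1,0)$. If $h=1$ and $\alpha,\beta\ge2$, take the solution with $1\le\mu\le\alpha-1$. Suppose $h\ge2$ and $\alpha+\beta\ge3$. The real solutions of \eqref{eq:choice} on the line $\alpha\lambda+\beta\mu=h\alpha\beta-1$ form a closed segment, whose length is $h(1-\frac2{\alpha+\beta})$ times the distance between consecutive lattice points. This factor is at least $1$ unless $h=2$ and $\alpha+\beta=3$, and in that case $(\lambda,\mu)=(1,1)$ works. If $\alpha=\beta=1$ and $h$ is odd, take $\lambda=\mu=(h-1)/2$.

It remains to treat $\alpha=\beta=1$ with $h$ even. If $h=2$, the form $\eta_0=dx\wedge dy/f$ is not logarithmic, because the curve $f=0$ is not lc. But $a_{\eta_0}(v)=|v(x)-v(y)|\ge0$ for every $D$-valuation $v$, which contradicts Lemma \ref{lem:local}(2). If $h\ge4$, consider the two forms with $\{\lambda,\mu\}=\{h/2,h/2-1\}$, and let $\chi^{j_1},\chi^{j_2}$ extend their characters. By \eqref{eq:estimate} both forms have $a_\eta(v)>-\frac1{2h}$ whenever $\delta\neq0$. So \eqref{eq:obstruct} gives $j_1,j_2<|H|/2h$. Let $H_0\subset H$ be the subgroup of scalars. Since $x^h/y^h$ is invariant, $|H|\le h|H_0|$, and hence $j_1,j_2<|H_0|$. The ratio of the two forms is $x/y$, so $j_1\equiv j_2\pmod{|H_0|}$. Thus $j_1=j_2$ and $x/y$ is $H$-invariant. Then $v(x)-v(y)$ is an integer of absolute value less than $1$, so every $D$-valuation has $\delta=0$, a contradiction.

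Hence we are in case (e). Take the invariant branch to be $x=0$. The equation of the pair contains both $x^2$ and $y^2$, so $x^2/y^2$ is invariant, and the scalars have index two in $H$. For a $D$-valuation $v$ we get $v(x)-v(y)\in\{0,\pm\frac12\}$. The form $\eta_0=dx\wedge dy/f$ is not logarithmic, and
\[
a_{\eta_0}(v)=v(y)-2\min\{v(x),v(y)\}.
\]
This equals $-1/e(v)$ if $v(x)=v(y)$, and is positive if $v(y)=v(x)+\frac12$. So for each admissible $j$, the inequality \eqref{eq:obstruct} holds for some $v$ with $v(x)=v(y)+\frac12$. As $v(x)>\frac12$, Lemma \ref{lem:local}(1) shows that the branch $x=0$ is not contained in $K_S$. Moreover $j/|H|\le jb(v)\le v(y)<1$. If $H\neq G$ we could have chosen $j>|H|$, so $H=G$.

We can now conclude. Since $\Sigma_Z$ is a rational forest, the components of $T$ are rational and unibranch, and every nodal subcurve of $T$ is a rational forest. A singular branch would give case (a), so the components are smooth. As $K_S$ is nef, (1) follows from adjunction. The support of $K_S$ is $G$-invariant and contains no germ of type (e), so it is nodal, which proves (2). Statement (3) was shown in the previous paragraph.
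\end{proof}

\begin{prop}\label{prop:K3}
$S$ is a K3 surface.
\end{prop}

\begin{proof}
Since $q(S)=0$, we have to show that $K_S=0$. Suppose not. If $S$ has Kodaira dimension one, the canonical bundle formula with $p_g=1$ and $q=0$ shows that the support of $K_S$ is the union of the multiple fibers of the elliptic fibration. A multiple fiber is never a rational forest \cite[V.7 and V.12]{BHPV}. So $S$ is of general type, $K_S^2\ge1$, and $K_S$ is connected. By Proposition \ref{prop:nodal} its dual graph is a tree. This tree has a fork, because chains of curves of self-intersection at most $-2$ are negative definite.

Suppose there is exactly one fork $R$, and let $k\ge1$ be its multiplicity in $K_S$. The strict transform of $R$ meets the rest of $\Sigma_Z$ in at least three points, so it dominates a curve on the minimal resolution $Y$. Thus $a_\omega(R)\le1$, that is, $k<e(R)$. Let $\psi:S\to S'$ contract the other components of $K_S$ to cyclic quotient singularities, and put $R'=\psi(R)$. Then $K_{S'}=kR'$. As $p_g=1$ and $q=0$, Serre duality shows that the inclusion $\cO_{S'}\subset\cO_{S'}(kR')$ induces isomorphisms on all cohomology groups. So the quotient sheaf has no cohomology. It has a filtration with graded pieces
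\[
\cG_d=\cO_{S'}(dR')/\cO_{S'}((d-1)R'),\qquad1\le d\le k.
\]
The inertia group of $R$ fixes $R'$ pointwise, and it acts on the $\cG_d$ by distinct characters because $k<e(R)$. Hence the filtration splits as one of she-aves of vector spaces, and $H^1(\cG_1)=0$. But $\lfloor\psi^*R'\rfloor=R$ and $R^1\psi_*\cO_S=0$, so $\cG_1\cong\cO_R(R)$. This has degree at most $-2$, a contradiction.

So there are two forks $R_0$ and $R_{\ell+1}$, joined by a chain $R_1,\dots,R_\ell$ of $\ell\ge0$ curves of valency two. Together with two more neighbors of each fork, these are $6+\ell$ curves forming an affine Dynkin diagram of type $\tilde D$. Their intersection matrix is negative semidefinite, so $t\ge7+\ell$. By \eqref{eq:count},
\begin{equation}\label{eq:short}
K_S^2+\ell\le16-n.
\end{equation}
Thus $n=13,14$ or $15$, and we put $p=13,7$ or $5$ respectively. In a tree with two forks and at most $t$ vertices, every valency is at most $t-3\le19-n<p$. Hence an element $\tau\in G$ of order $p$ preserves every component of $K_S$, and fixes $R_0$ and $R_{\ell+1}$ pointwise.

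For $i\ge1$ let $w_i\in\bZ/p$ be the weight of $\tau$ on the tangent line of $R_i$ at $R_{i-1}\cap R_i$, and put $w_0=0$. Comparing the weights of the normal bundle of $R_i$ at its two nodes gives
\[
w_{i+1}=-(R_i^2)w_i-w_{i-1}.
\]
As $w_1\neq0$ and $w_{\ell+1}=0$, the prime $p$ divides the determinant of the matrix $(-R_i.R_j)_{1\le i,j\le\ell}$, which we take to be $1$ if $\ell=0$. On the other hand
\[
\sum_{i=1}^\ell\big(-(R_i^2)-2\big)=\sum_{i=1}^\ell(K_S.R_i)\le K_S^2.
\]
By \eqref{eq:short}, the determinant is therefore a positive integer which is at most $5$, $3$ or $1$ for $n=13$, $14$ or $15$ respectively. This is a contradiction.
\end{proof}

We are thus left with a purely non-symplectic automorphism of a K3 surface, whose nontrivial powers fix only rational curves. We need the following facts about such automorphisms.

\begin{lem}\label{lem:lefschetz}
Let $\sigma$ be an automorphism of order $n$ of a K3 surface, acting on the two-form by $\zeta=e^{2\pi i/n}$. Assume that every curve fixed pointwise by a nontrivial power of $\sigma$ is rational.
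\begin{enumerate}
\item $n\notin\{15,16,18\}$.
\item If $n=17$, then $\sigma$ fixes no curve pointwise.
\item If $n=13$, then $\sigma$ fixes exactly one curve pointwise, and has no fixed point with eigenvalues $(\zeta^6,\zeta^{-5})$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\gamma$ be the number of curves fixed pointwise by $\sigma$, and $r\le20$ the rank of the invariant lattice. By \cite[Theorem 2.4 and Table 1]{AST11}, we have $\gamma=(r-6)/16$ if $n=17$. If $n=13$, the same table gives $\gamma=(r+2)/12$, and the number of fixed points of the type in (3) is $2\gamma-2$. This proves (2) and (3).

For (1), put
\[
c_a=\frac{1+\zeta^a}{2(1-\zeta^a)}=\frac i2\cot\frac{\pi a}{n}.
\]
At an isolated fixed point the eigenvalues are $(\zeta^a,\zeta^b)$ with $a+b\equiv1\pmod n$. The holomorphic Lefschetz formula \cite[Theorem 4.6]{AS68} says that
\[
1+\zeta^{-1}=\sum\frac1{(1-\zeta^a)(1-\zeta^b)}+\gamma\frac{1+\zeta}{(1-\zeta)^2},
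\]
the sum being over the isolated fixed points. Multiplying by $1-\zeta$, we get
\[
\zeta^{-1}-\zeta=\sum(c_a+c_b)+2\gamma c_1.
\]
Suppose $\gcd(a,n)>1$ at some point. Then a nontrivial power of $\sigma$ fixes a smooth rational curve tangent to the $\zeta^a$-eigenline. On this curve $\sigma$ has exactly one other fixed point. Its eigenvalues are $(\zeta^{-a},\zeta^{1+a})$, so it is isolated. Since $c_{-a}=-c_a$, the terms with $\gcd(a,n)>1$ cancel in pairs. Hence $4\sin(2\pi/n)$ is an integral linear combination of the numbers
\[
u_k=\cot(\pi k/n),\qquad1\le k<n/2,\quad\gcd(k,n)=1.
\]
These are linearly independent over $\bQ$ by \cite{Oka81}. But a direct computation in the cyclotomic field gives
\[
4\sin\frac{2\pi}{n}=
\begin{cases}
\frac12(u_1-u_2+u_4-u_7)&\text{if }n=15,\\
\frac12(u_1-u_3-u_5+u_7)&\text{if }n=16,\\
\frac13(u_1-u_5-2u_7)&\text{if }n=18,
\end{cases}
\]
and none of these combinations is integral.
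\end{proof}

\begin{thm}\label{thm:large}
If $n=\bw(X)\ge13$, then $n\le14$ and $\lct(X,D)\le3/4$.
\end{thm}

\begin{proof}
By Propositions \ref{prop:nodal} and \ref{prop:K3}, $T$ consists of $(-2)$-curves, and Lemma \ref{lem:lefschetz} applies to a generator $\sigma$ of $G$.

Suppose $T$ is not a rational forest. A scalar acts on $\omega$ by its square and $\chi$ is faithful, so the subgroup in Proposition \ref{prop:nodal}(3) has odd order. Thus $n\equiv2\pmod4$. Since $t\ge2$, \eqref{eq:count} gives $n\in\{14,18\}$, and so $n=14$ by Lemma \ref{lem:lefschetz}.

Suppose $T$ is a rational forest. Forests of $(-2)$-curves with no fork, or with at most five components, are negative semidefinite. So by \eqref{eq:big}, $T$ has a fork and $t\ge6$, whence $n\le17$. If $n=13$ or $17$, then $n$ is a prime larger than $t$, so $\sigma$ preserves every component of $T$ and fixes every fork pointwise. Lemma \ref{lem:lefschetz} now excludes $n=15,16,17$. This proves $n\le14$.

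Assume next that $\lct(X,D)>3/4$. By Proposition \ref{prop:notlc}, $(X,D)$ is not lc at some point $p$. Write $(X,p)\cong(\bC^2/\Gamma,0)$, where $\Gamma$ contains no reflections. The pullback of $D$ to $\bC^2$ has log canonical threshold strictly between $3/4$ and $1$, so it is an ordinary cusp. The group $\Gamma$ preserves its tangent line. So we may assume that $\Gamma$ is diagonal and that the equation is $y^2-x^3$ plus terms of higher order for the weights $(2,3)$. It follows that $p$ has type $\frac1r(2,3)$ with $\gcd(r,6)=1$. Also $r>1$, since $\Sigma$ is nodal.

Let $X'\to X$ be the blowup of $p$ with weights $\frac1r(2,3)$, and $R$ its exceptional curve. The log discrepancy of $(X,\frac1nD)$ at $R$ is $\frac1r(5-\frac6n)$. It lies in $\frac1n\bZ$, so $r$ divides $5n-6$. For $n=14$ we have $5n-6=64$, a contradiction. Thus $n=13$ and $r=59$, and the log discrepancy is $1/13$. So the cover is totally ramified along $R$, and $\omega$ does not vanish along the divisor $\tilde R$ over it. As $K_S=0$, this divisor is a curve on $S$, and it is the unique curve fixed pointwise by $\sigma$. Hence $\tilde R$ is the only fork of $T$, and its connected component consists of $\tilde R$ and some chains attached to it, which we call arms. We shall bound their lengths.

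The weights of $\sigma$ on the $i$-th curve of an arm are $\pm i$, so the far fixed point of that curve has eigenvalues $(\zeta^{i+1},\zeta^{-i})$. By Lemma \ref{lem:lefschetz}(3), every arm has length at most $4$.

Since $\tilde R$ is a fork, $R$ appears on $Y$, so $Y$ is the minimal resolution of $X'$. On $R$ the surface $X'$ has two cyclic quotient singularities $p_2$ and $p_3$, of orders $2$ and $3$, and the strict transform of $D$ meets $R$ in one further point. So there are exactly three arms, one over each of these points, and the arm over $p_i$ is mapped to $p_i$. Its curves are $G$-invariant, unramified and not in the zero locus of $\omega$. They therefore induce distinct divisors of log discrepancy $1$ over the toric germ $(X',\frac{12}{13}R)$ at $p_i$.

Such divisors are toric, because their log discrepancy for the full toric boundary is an integer less than $1$. Let $\rho_1,\rho_2$ be the primitive generators of the cone of $p_i$, with $\rho_1$ corresponding to $R$. The divisors in question are lattice points $(k_1\rho_1+k_2\rho_2)/i$ with $k_1,k_2\ge1$ and $k_1/13+k_2=i$, so there are at most $i-1$ of them.

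The three arms thus have lengths at most $1$, $2$ and $4$. So the connected component of $\tilde R$ is a subdiagram of $E_8$, and all other connected components of $T$ are chains. This contradicts \eqref{eq:big}.
\end{proof}

We now drop the standing assumptions and deduce the main theorem.

\begin{cor}\label{cor:main}
Let $X$ be a klt del Pezzo surface. Then $\bw(X)\le14$ and $\glct(X)\le21/2$. If $\bw(X)\neq14$, then $\glct(X)\le10$.
\end{cor}

\begin{proof}
Let $n=\bw(X)$. By Theorem \ref{thm:large} we have $n\le14$. If $n\le10$, then $\glct(X)\le n\le10$. Otherwise choose $D$ as above, so that $\glct(X)\le n\lct(X,D)$. If $n=11$ or $12$, then $(X,D)$ is not lc by Proposition \ref{prop:notlc}. A plane curve germ which is not lc has threshold at most $5/6$, so passing to an orbifold chart we get $\glct(X)\le5n/6\le10$. If $n=13$ or $14$, Theorem \ref{thm:large} gives $\glct(X)\le3n/4$, which is $39/4$ or $21/2$ respectively.
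\end{proof}

\begin{cor}\label{cor:complement}
Every projective surface of Fano type has an $m$-complement with $m\le14$.
\end{cor}

\begin{proof}
Let $g:X\to X'$ be the morphism to the anticanonical model. Then $X'$ is a klt del Pezzo surface and $g^*K_{X'}-K_X$ is effective, so the crepant pullback of an $m$-complement of $X'$ is one of $X$. Let $n=\bw(X')\le14$ and $D\in|-nK_{X'}|$. Either $\frac1nD$ is an $n$-complement, or Theorem \ref{thm:shokurov} applies.
\end{proof}

\section{Examples and questions}

The first example shows that the constants $14$ and $21/2$ cannot be lowered.

\begin{example}\label{ex:totaro}
Totaro's surface is the hypersurface
\[
X_{154}=(x_0^2+x_1^3x_2+x_1x_2^5x_3+x_3^{11}=0)\subset\bP(77,45,19,14).
\]
By \cite[Section 8]{Tot24} it is a klt del Pezzo surface with $\glct=21/2$. Its anticanonical sheaf is $\cO(1)$, so its bottom weight is $14$ and $D=(x_3=0)$. Since $\glct\le14\lct(X_{154},D)$, equality holds in both bounds of Theorem \ref{thm:large}.
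\end{example}

The bottom weight does not single out this surface. The complete intersection $X_{64,70}\subset\bP(45,32,25,19,14)$ of \cite{KP15} also has bottom weight $14$, and its threshold is $28/3$. Our argument does not decide whether the threshold characterizes $X_{154}$.

\begin{que}
Is $X_{154}$ the only klt del Pezzo surface with $\glct=21/2$? What is the full list of klt del Pezzo surfaces of bottom weight $14$?
\end{que}

The next two examples concern the hypotheses of the main theorem. The bound fails if $-K_X$ is only assumed to be nef, and it fails for pairs with standard coefficients.

\begin{example}
There are klt surfaces with $K_X\sim_\bQ0$ and index $19$, obtained as quotients of K3 surfaces \cite[Proposition 6.1]{ETW22}. For them $|-mK_X|=\emptyset$ for $1\le m\le18$. Here $D=0$, and what fails in our proof is \eqref{eq:big}.
\end{example}

\begin{example}
Let $L_1,\dots,L_4\subset\bP^2$ be general lines, let $(a_1,\dots,a_4)=(2,3,11,13)$, and put $\Delta=\sum(1-\frac1{a_i})L_i$. The pair $(\bP^2,\Delta)$ is klt, and $-(K_{\bP^2}+\Delta)$ has degree $1/858$. The divisor $\lfloor-m(K_{\bP^2}+\Delta)\rfloor$ has degree
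\[
\frac m{858}-\sum_{i=1}^4\Big\{\frac m{a_i}\Big\}.
\]
For $1\le m<66$ one of the fractional parts is at least $1/13>m/858$, so there are no sections. For $m=66$ the degree is zero.
\end{example}

Finally, we used characteristic zero for vanishing theorems, for the topology of the cyclic cover, and to linearize the group action.

\begin{que}
Does every klt del Pezzo surface over an algebraically closed field of positive characteristic have bottom weight at most $14$?
\end{que}

\end{document}
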